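\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Hom}{Hom}

\title[Complements of coregularity zero]{Complements of coregularity zero in positive characteristic}
\author{Claude}
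\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,B)$ be a globally $F$-split log Calabi--Yau pair of coregularity zero, of any dimension and in any positive characteristic. We prove that $X$ has a $2$-complement, and that $\lcm(2,\lambda)(K_X+B)\sim 0$ whenever $\lambda B$ is integral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a normal projective variety over an algebraically closed field. An \emph{$r$-complement} of $X$ is a $\Q$-divisor $B\geq 0$ such that $(X,B)$ is log canonical and $r(K_X+B)\sim 0$. The pair $(X,B)$ is then called \emph{log Calabi--Yau}, and the least such $r$ is its \emph{index}. Much of the boundedness theory of Fano varieties rests on Shokurov's insight \cite{Sho00} that a complement can be replaced by one of controlled index. In characteristic zero this was established by Birkar.

\begin{theorem}[{\cite[Theorem 1.7]{Bir19}}]
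In characteristic zero, every klt Fano variety of dimension $n$ has an $r$-complement, where $r$ depends only on $n$.
\end{theorem}

The proof uses the Minimal Model Program, the canonical bundle formula and Kawamata--Viehweg vanishing, and the last two can fail in characteristic $p>0$. There, a natural supply of complements comes from Frobenius splittings \cite[Theorem 4.3]{SS10}. However, a splitting only gives a $(p-1)$-complement. For such pairs, boundedness of complements and the index conjecture take the following form.

\begin{question}\label{q-main}
Let $(X,B)$ be a globally sharply $F$-split log Calabi--Yau pair of dimension $n$.
\begin{enumerate}
\item[(a)] Does $X$ have an $r$-complement with $r$ depending only on $n$?
\item[(b)] If $\lambda B$ is integral, is the index of $(X,B)$ bounded in terms of $n$ and $\lambda$?
\end{enumerate}
\end{question}

We answer both parts, for all $n$ and $p$, when $(X,B)$ has \emph{coregularity zero}. This means that on some birational model, $n$ divisors of log discrepancy zero cross transversally at a point (Definition \ref{d-corner}). Toric pairs, Looijenga pairs and the pairs with maximal boundary of mirror symmetry are of this kind. The bounds we obtain do not even depend on $n$.

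\begin{theorem}\label{t-main}
Let $(X,B)$ be a log Calabi--Yau pair of coregularity zero over an algebraically closed field of characteristic $p>0$. Assume that its index is prime to $p$ or, equivalently, that it is globally sharply $F$-split. Let $r>0$ be an integer prime to $p$, which is even if $p>2$. Then $X$ has an $r$-complement $B^+$ such that
\begin{enumerate}
\item[(a)] $rB^+\geq\lfloor rB\rfloor$;
\item[(b)] $(X,B^+)$ is globally sharply $F$-split and has coregularity zero.
\end{enumerate}
In particular, $X$ has a $2$-complement, and a $1$-complement if $p=2$.
\end{theorem}

No positivity is imposed on $-K_X$, and no resolution of singularities is assumed.

\begin{remark}
The closest earlier results are the following.
\begin{enumerate}
\item[(a)] In characteristic zero, Filipazzi, Mauri and Moraga bounded the index of pairs of coregularity zero \cite[Theorem 1]{FMM22}. Figueroa, Filipazzi, Moraga and Peng constructed $2$-complements on varieties of coregularity zero which are of Fano type \cite[Theorem 4]{FFMP22}. See also \cite[Appendix B]{ABB23}.
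\item[(b)] In positive characteristic, the results known to us concern dimension at most three. For threefolds of Fano type in large characteristic we refer to Jiang \cite{Jia26} and to the work of J.~Liu cited there.
\end{enumerate}
\end{remark}

Part (a) of Theorem \ref{t-main} gives complements of pairs, and carries the index theorem of \cite{FMM22} over to positive characteristic.

\begin{corollary}\label{c-index}
Let $(X,B)$ be as in Theorem \ref{t-main}. Let $0\leq\Delta\leq B$, let $\lambda>0$ be an integer such that $\lambda\Delta$ is integral, and set $r=\lcm(2,\lambda)$.
\begin{enumerate}
\item[(a)] If $p\nmid\lambda$, then $X$ has an $r$-complement $B^+\geq\Delta$ of coregularity zero.
\item[(b)] If $\Delta=B$, then $r(K_X+B)\sim0$. If moreover $p=2$, then $\lambda(K_X+B)\sim0$.
\end{enumerate}
\end{corollary}

The factor $2$ is needed for every odd $p$ (Example \ref{e-sharp}). Since the bounds are independent of $p$, they also have a consequence in characteristic zero. Schwede and Smith \cite{SS10} asked whether a variety of dense globally $F$-split type is of Calabi--Yau type; for surfaces see \cite{GT16}. We settle the following case, in which the boundaries on the various reductions need not be related to each other.

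\begin{corollary}\label{c-ss}
Let $X$ be a normal projective variety over an algebraically closed field of characteristic zero, and fix a model of $X$ over a finitely generated subring $A$. Suppose that, for a dense set of closed points of $\operatorname{Spec}A$, the geometric fibre carries a globally sharply $F$-split log Calabi--Yau pair of coregularity zero. Then $X$ has a $2$-complement.
\end{corollary}

\begin{remark}
We do not answer Question \ref{q-main} in positive coregularity, and we do not treat pairs whose index is divisible by $p$.
\end{remark}

\textbf{Sketch of the proof.}
Fix a point as in the definition of coregularity zero. Let $\Gamma$ be the monoid of those $r$ for which $-rK_X$ has a section that is invertible there, in logarithmic coordinates. The Cartier operator lowers degrees in $\Gamma$. This gives $p-1\in\Gamma$, and reduces the theorem to finding an element of $\Gamma$ congruent to $-2$ modulo $p-1$, for $p$ odd.

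A section of degree $p-1$ defines a cyclic cover of $X$ with a logarithmic volume form $\Omega$, on which the Galois group acts by a faithful character. We look for a logarithmic form $\eta$ with the inverse character and nonzero residue, since $\eta\Omega$ then descends to $X$. Working over $\overline\F_p$, we find it in three steps.
\begin{enumerate}
\item[(i)] The part of the top $\Z_p$-cohomology of the cover which pairs with $\Omega$ is free of rank one (Proposition \ref{p-free}). We kill Bockstein maps on \'etale covers, in the spirit of Patakfalvi and Zdanowicz \cite{PZ21}, and control the resulting tower as Katz and Lang do in \cite{KL81}.
\item[(ii)] Our point defines a cohomology class which lies in a natural $\Q$-structure. By (i) it involves one faithful character, so it involves the inverse character too. In characteristic zero, rational structures of weight zero were used to study indices in \cite{Ish00,KX16,FMM22}.
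\item[(iii)] The new component of this class might be divisible by $p$, and hence invisible to differential forms. We overcome this by multiplying cohomology classes by Teichm\"uller lifts of functions (Proposition \ref{p-key}).
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}
\begin{enumerate}
\item[(a)] We write $k$ for an algebraically closed field of characteristic $p>0$, and $X$ for a normal projective variety over $k$ of dimension $n\geq1$.
\item[(b)] On a normal $k$-scheme $Z$ of pure dimension $n$, the sheaf $\omega_Z$ consists of the rational $n$-forms which are regular in codimension one. We view sections of $-rK_X$ as rational sections of $\omega_X^{\otimes-r}$.
\item[(c)] A pair $(X,B)$ is \emph{globally sharply $F$-split} if $\cO_X\to F^e_*\cO_X(\lceil(p^e-1)B\rceil)$ splits for some $e>0$. If $K_X+B$ is $\Q$-Cartier, such a pair is log canonical \cite[Theorem 3.3]{HW02}.
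\item[(d)] If $j\colon S\to Z$ is an open immersion into a proper $k$-scheme, then $H^i_c(S,\Z/p^a)=H^i_{\text{\'et}}(Z,j_!\Z/p^a)$. These groups are finite and independent of $Z$, and their limit is $H^i_c(S,\Z_p)$. On $p$-power torsion sheaves, $H^i_c(S,-)$ vanishes for $i>\dim S$ \cite[X, 5.2]{SGA4}.
\item[(e)] We write $W_a$ for Witt vectors of length $a$, and $[h]$ for the Teichm\"uller lift of $h$.
\end{enumerate}

\subsection{Corners}

\begin{definition}\label{d-corner}
A \emph{corner} of $X$ consists of a proper birational morphism $Y\to X$ from a normal variety, a smooth closed point $y\in Y$, and regular parameters $x_1,\dots,x_n$ at $y$. Put $\dlog x=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$. For $r\in\Z$, we write a rational section of $\omega_X^{\otimes-r}$ as $s=f_s(\dlog x)^{-r}$, and we call $s$ \emph{invertible at the corner} if $f_s\in\cO_{Y,y}^\times$.

A log Calabi--Yau pair $(X,B)$ has \emph{coregularity zero} if, for some corner, the crepant pull-back of $B$ to $Y$ equals $\Div(x_1\cdots x_n)$ near $y$.
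\end{definition}

If $B=\frac1m\Div(s)$ with $s\in H^0(X,-mK_X)$, this says that $s$ is invertible at some corner.

A corner is \emph{adapted} to a nonempty open set $U\subseteq X$ if $y$ has a neighbourhood $Y_0$ such that $Y_0\setminus\{x_1\cdots x_n=0\}$ maps isomorphically onto an open subset of $U$.

\begin{lemma}\label{l-adapt}
Given a corner and a nonempty open set $U\subseteq X$, there is a corner adapted to $U$ such that every section invertible at the old corner is invertible at the new one.
\end{lemma}

\begin{proof}
Choose $0\neq g\in\cO_{Y,y}$ such that, near $y$, the locus $\{g\neq0\}$ maps by an open immersion to $U$. Take a smooth projective subdivision of the positive orthant which refines the normal fan of the Newton polyhedron of $g$. It defines the blow-up of a monomial ideal near $y$, which we extend to a normalised blow-up of $Y$. At the origin of any of its toric charts, $g$ is a monomial times a unit. The form $\dlog x$ changes only by a sign, so this origin is the required corner.
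\end{proof}

\subsection{The Cartier operator}

Let $C$ be the Cartier operator on rational $n$-forms. It is additive, preserves regular forms, commutes with separable extensions, and satisfies $C(f^p\eta)=fC(\eta)$. For $q=p^e$ and $r\geq0$, the rule
\[
\Tr_q(\eta\otimes t^q)=C^e(\eta)\otimes t,
\]
where $t$ is a rational section of $\omega_X^{\otimes-(r+1)}$, sends rational sections of $-(q(r+1)-1)K_X$ to rational sections of $-rK_X$.

\begin{lemma}\label{l-cartier}
Fix a corner of $X$.
\begin{enumerate}
\item[(a)] For every prime divisor $P$ on $X$ we have $\ord_P\Tr_q(s)\geq\lfloor\ord_P(s)/q\rfloor$.
\item[(b)] If $s$ is invertible at the corner, then so is $\Tr_q(s)$.
\item[(c)] If $f\in\cO_{Y,y}[1/x_1\cdots x_n]$ and $f\dlog x$ is fixed by $C$, then $f\in\cO_{Y,y}$.
\item[(d)] If $r>0$ is prime to $p$ and $s\in H^0(X,-rK_X)$ is invertible at the corner, then $(X,\frac1r\Div(s))$ is globally sharply $F$-split.
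\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $C^e$ is $q^{-1}$-linear and preserves regular forms. Parts (b) and (c) follow from the formula
\[
C^e\Big(\sum_{u\in\Z^n}c_ux^u\dlog x\Big)=\sum_{u\in\Z^n}c_{qu}^{1/q}x^u\dlog x.
\]
For (d), put $B=\frac1r\Div(s)$ and take $q=p^e>1$ with $q\equiv1\bmod r$. By (a), $f\mapsto\Tr_q(fs^{(q-1)/r})$ is a map $F^e_*\cO_X((q-1)B)\to\cO_X$. By (b), it sends $1$ to a nonzero constant.
\end{proof}

Conversely, a splitting of a log Calabi--Yau pair $(X,B)$ gives a member of $|(1-q)K_X|$ which is at least $(q-1)B$, and hence equal to it. So $(q-1)(K_X+B)\sim0$. This proves the equivalence of the two hypotheses in Theorem \ref{t-main}.

\subsection{Cohomology with $p$-adic coefficients}

Let $Z$ be a normal proper $k$-scheme of pure dimension $n$, possibly disconnected. Let $j\colon S\to Z$ be a dense open subset, and let $I$ be the ideal of its reduced complement. A form $\eta\in H^0(S,\omega_S)$ defines a map of \'etale sheaves $j_!\F_p\to\omega_Z$, and thus a functional
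\[
\langle\eta,-\rangle\colon H^n_c(S,\F_p)\to H^n(Z,\omega_Z)\xrightarrow{\mathrm{tr}}k.
\]
By functoriality of the trace, the pairing is independent of $Z$, compatible with shrinking $S$, and invariant under automorphisms. We extend it $k$-linearly, and we apply it to classes with coefficients in $\Z_p$ or $W(k)$ by reducing them modulo $p$.

\begin{lemma}\label{l-witt}
In this situation the following hold.
\begin{enumerate}
\item[(a)] $H^i_c(S,\F_p)$ is the subgroup of $H^i(Z,I)$ fixed by Frobenius.
\item[(b)] For every nonzero $z\in H^n_c(S,\F_p)$ there is $\eta\in H^0(S,\omega_S)$ with $C\eta=\eta$ and $\langle\eta,z\rangle\neq0$.
\item[(c)] Every $h\in H^0(S,\cO_S)$ induces a $\Z_p$-linear map
\[
\mu_h\colon H^n_c(S,\Z_p)\to H^n_c(S,\Z_p)\otimes_{\Z_p}W(k),
\]
independent of $Z$ and compatible with shrinking $S$. If $\Omega\in H^0(S,\omega_S)$ and $C\Omega=\Omega$, then $\langle\Omega,\mu_h(z)\rangle=\langle h\Omega,z\rangle$.
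\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the sequence $0\to j_!\F_p\to I\xrightarrow{F-1}I\to0$, because $F-1$ is surjective on finite-dimensional $k$-vector spaces. Splitting $H^i(Z,I)$ into the parts where $F$ is bijective and nilpotent, we also get
\begin{equation}\label{eq-stable}
H^i_c(S,\F_p)\otimes k\cong\varinjlim_FH^i(Z,I).
\end{equation}
Serre duality identifies the dual of $H^n(Z,I)$ with $\Hom(I,\omega_Z)$, and makes $C$ adjoint to $F$. The fixed subgroups of $F$ and $C$ are therefore dual $\F_p$-vector spaces, which gives (b).

For (c), put $\mathcal W_a=\varinjlim_FW_a(I)$. The $p$-adic filtration of $\mathcal W_a$ has graded pieces $\mathcal W_1$. By \eqref{eq-stable} and induction on $a$, the natural map $j_!\Z/p^a\to W_a(I)$ induces isomorphisms
\[
H^i_c(S,\Z/p^a)\otimes W(k)\cong H^i(Z,\mathcal W_a).
\]
The sheaf $W_a(I)$ restricts to $W_a\cO_S$ on $S$. By adjunction, the section $[h]$ thus defines a second map $j_!\Z/p^a\to W_a(I)$, whatever the poles of $h$ on $Z$ may be. It induces $H^n_c(S,\Z/p^a)\to H^n(Z,\mathcal W_a)$, and $\mu_h$ is the limit of these maps. The construction commutes with shrinking $S$ and with pull-back to a compactification dominating $Z$.

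A form $\Omega$ fixed by $C$ has at most simple poles, so it lies in $\Hom(I,\omega_Z)$. The associated functional $\ell$ on $H^n(Z,I)$ satisfies $\ell\circ F=\ell^p$, and hence factors through the colimit in \eqref{eq-stable}. Therefore $\langle\Omega,\mu_h(-)\rangle$ is induced by $j_!\F_p\xrightarrow{h}I\xrightarrow{\Omega}\omega_Z$, as claimed.
\end{proof}

The next lemma is the $p$-adic version of Deligne's description of weight zero cohomology.

\begin{lemma}\label{l-rational}
Let $k=\overline\F_p$. For separated $k$-schemes $S$ of finite type, there are $\Q$-subspaces $\Lambda^i(S)\subseteq H^i_c(S,\Q_p)$ such that
\begin{enumerate}
\item[(a)] $\Lambda^i(S)\otimes_\Q\Q_p\to H^i_c(S,\Q_p)$ is injective, and $\Lambda^0(\operatorname{Spec}k)=\Q$;
\item[(b)] they are preserved by automorphisms, by push-forward along open immersions, and by the connecting maps $H^{i-1}_c(S_1,\Q_p)\to H^i_c(S\setminus S_1,\Q_p)$ for $S_1\subseteq S$ closed.
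\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=Z\setminus D$ with $Z$ proper and $D$ closed. By \cite{dJ96} and \cite[6.2]{Del74}, there are compatible proper hypercoverings $Z_\bullet\to Z$ and $D_\bullet\to D$ with smooth projective terms. Cohomological descent gives a spectral sequence
\[
E_1^{a,b}=H^b(Z_a,\Q_p)\oplus H^b(D_{a-1},\Q_p)\Rightarrow H^{a+b}_c(S,\Q_p).
\]
Its row $b=0$ has a $\Q$-structure, given by locally constant $\Q$-valued functions. We let $\Lambda^i(S)$ be the image of the resulting $\Q$-structure on $E_2^{i,0}$.

Any finite part of the construction is defined over a finite field. The $\Q_p$-cohomology of a smooth projective variety is the unit root part of its crystalline cohomology \cite[II.5]{Ill79}. Hence the Frobenius eigenvalues on $E_1^{a,b}$ are Weil numbers of weight $b$ \cite{KM74}. It follows that no nonzero differential reaches $E_2^{i,0}$, and that $E_2^{i,0}$ is the weight zero part of $H^i_c(S,\Q_p)$. This proves (a).

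Morphisms of hypercovered pairs, and the connecting maps of hypercovered triples, respect the $\Q$-structures on the rows $b=0$. Any two choices are dominated by a third. Thus $\Lambda^i(S)$ is independent of the choices and satisfies (b).
\end{proof}

\section{The top cohomology of a Frobenius splitting}\label{s-top}

In this section we attach a free $\Z_p$-module of rank one to a Frobenius splitting. The coregularity plays no role here. We assume that $k=\overline\F_p$ and that $p$ is odd.

\subsection{The cyclic cover}\label{ss-cover}

Let $\theta\in H^0(X,(1-p)K_X)$ satisfy $\Tr_p(\theta)=1$. By Lemma \ref{l-cartier}(a), the coefficients of $\Theta=\frac1{p-1}\Div(\theta)$ are at most one. Choose a Cohen--Macaulay open set $V\subseteq X$ whose complement has codimension at least three; this is possible since $X$ is normal. Put $U=V\setminus\Supp\Theta$.

Write $\theta=f\omega_0^{1-p}$ for a rational $n$-form $\omega_0$. Let $\pi\colon X'\to X$ be the normalisation of $X$ in the \'etale algebra $k(X)[t]/(t^{p-1}-f)$, and put
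\[
U'=\pi^{-1}(U),\qquad\Omega=\omega_0/t.
\]
Then $\theta=\Omega\otimes(\Omega^{-1})^p$, so the equality $\Tr_p(\theta)=1$ means that $C\Omega=\Omega$.

The group $G=\F_p^\times$ acts on $X'$ with $g^*\Omega=g\Omega$. A $\Z_p[G]$-module $M$ is the direct sum of the eigenspaces $M_j$, for $j\in\Z/(p-1)$, on which $g$ acts by $[g]^j$. Forms in the $j$-th eigenspace pair trivially with all cohomology eigenspaces except the $(-j)$-th.

\begin{lemma}\label{l-eigen}
The form $\Omega$ generates $\omega_{U'}$. For $i\geq n-1$, multiplication by $\Omega$ induces an injection
\[
H^i_c(U',\F_p)_{-1}\hookrightarrow H^i(X,\omega_X).
\]
Moreover, $H^n_c(U',\F_p)_{-1}\cong\F_p$.
\end{lemma}

\begin{proof}
Let $P$ be a prime divisor on $X$ with coefficient $b$ in $\Theta$, and let $P'$ lie over $P$ with ramification index $d$. The ramification is tame, and $d=1$ if $b=0$. We have $\ord_{P'}\Omega=d(1-b)-1$, which proves the first assertion.

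Let $I$ be the ideal of $\pi^{-1}(\Supp\Theta)_{\mathrm{red}}$. For a rational form $\eta$ on $X$ we get
\[
\ord_{P'}(\eta/\Omega)=d(\ord_P\eta+b).
\]
If $0<b\leq1$, this is positive exactly when $\ord_P\eta\geq0$. Hence multiplication by $\Omega$ is an isomorphism $(\pi_*I)_{-1}\cong\omega_X$, as both sheaves are reflexive.

The complement of $U'$ in $X'\setminus\pi^{-1}(\Supp\Theta)$ has dimension at most $n-3$, so removing it does not change $H^i_c$ for $i\geq n-1$. The injection now comes from Lemma \ref{l-witt}(a). Finally, Frobenius is nonzero on the line $H^n(X',I)_{-1}$, because the dual line is spanned by the $C$-fixed form $\Omega$.
\end{proof}

\subsection{Absence of torsion}

\begin{proposition}\label{p-free}
We have $H^n_c(U',\Z_p)_{-1}\cong\Z_p$.
\end{proposition}

\begin{proof}
\emph{Step 1: a tower of covers.}
We construct connected finite \'etale covers $V_i\to V$, starting from $V_0=V$. Given $V_i$, let $X_i$ be the normalisation of $X$ in $k(V_i)$. Since $X_i$ is normal and $X_i\setminus V_i$ has codimension at least three, $H^1(V_i,\cO_{V_i})$ is finite-dimensional by Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}.

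The pull-back of $\theta$ splits the Frobenius of $V_i$, so $F$ is bijective on this space. Hence $H^1(V_i,\cO_{V_i})$ is spanned by its fixed subgroup $H^1(V_i,\F_p)$, which is finite. Let $V_{i+1}\to V_i$ be the maximal abelian \'etale cover of exponent $p$. Then
\begin{equation}\label{eq-zero}
H^1(V_i,\cO_{V_i})\to H^1(V_{i+1},\cO_{V_{i+1}})\quad\text{is zero.}
\end{equation}
Each $\pi_1(V_i)$ is a characteristic subgroup of $\pi_1(V)$, and the quotient $P_i$ is a $p$-group. Put $U_i'=U'\times_VV_i$. Lemma \ref{l-eigen} applies to $X_i$, $V_i$ and the pull-back of $\theta$.

\emph{Step 2: the trace $H^{n-1}_c(U'_{i+1},\F_p)_{-1}\to H^{n-1}_c(U'_i,\F_p)_{-1}$ is zero.}
By Lemma \ref{l-eigen}, it is enough to show that the trace
\[
H^{n-1}(X_{i+1},\omega_{X_{i+1}})\to H^{n-1}(X_i,\omega_{X_i})
\]
is zero. Put $\mathcal D_i=R\mathcal Hom(\omega_{X_i},\omega^\bullet_{X_i}[-n])$. The dual map is $H^1(X_i,\mathcal D_i)\to H^1(X_{i+1},\mathcal D_{i+1})$. As $V_i$ is Cohen--Macaulay, $\mathcal D_i|_{V_i}=\cO_{V_i}$, and the dual map is compatible with \eqref{eq-zero} under restriction.

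It remains to see that $H^1(X_i,\mathcal D_i)\to H^1(V_i,\cO_{V_i})$ is injective for every $i$. The complex $\omega^\bullet_{X_i}[-n]$ is represented by a complex whose term of degree $c$ is a sum of injective hulls of points of codimension $c$. So $\mathcal D_i$ has no cohomology with supports in $X_i\setminus V_i$ in degrees less than three, and injectivity follows.

\emph{Step 3: passage to the limit.}
Put $N_i=H^n_c(U_i',\Z_p)_{-1}$. Since $H^n_c$ is right exact, we have $N_i/p\cong\F_p$ by Lemma \ref{l-eigen}, the traces $N_{i+1}\to N_i$ are surjective, and $N_0$ is the module of $P_i$-coinvariants of $N_i$.

The Bockstein map sends $H^{n-1}_c(U_i',\F_p)_{-1}$ onto $N_i[p]$. By Step 2, the trace $N_{i+1}\to N_i$ therefore kills $N_{i+1}[p]$. It follows that $N_\infty=\varprojlim N_i$ is not finite, since otherwise the traces would eventually be isomorphisms of nonzero finite $p$-groups. Thus $N_\infty\cong\Z_p$.

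The group $\pi_1(V)$ acts on $N_\infty$ through the pro-$p$ group $\varprojlim P_i$, and so by a character $\kappa\colon\pi_1(V)\to1+p\Z_p$. If $\kappa$ is trivial, then $N_0\cong N_i$ for all $i$, and the proposition follows.

\emph{Step 4: $\kappa$ is trivial.}
Let $R\subseteq V$ be a smooth projective curve cut out on $X$ by $n-1$ general very ample divisors. Choose a finite field over which $X$, $V$, $R$, $\theta$ and $X'$ are defined, and let $\varphi$ be the Frobenius element of its absolute Galois group. It acts on the schemes $V$ and $U'$, commuting with $G$.

Since the subgroups $\pi_1(V_i)$ are characteristic, $\varphi$ lifts compatibly to the $V_i$. The lifts act on $N_\infty$ and normalise $\varprojlim P_i$. As $\operatorname{Aut}(N_\infty)$ is abelian, $\kappa$ is invariant under $\varphi$.

Because $p$ is odd, $1+p\Z_p\cong\Z_p$. If $\kappa$ were nontrivial, we would obtain a $\varphi$-invariant surjection $\pi_1(V)\to\Z_p$. Let $\widetilde X$ be the normalisation of $X$ in the associated cover of degree $p$. The preimage of $R$ in the variety $\widetilde X$ is an intersection of $n-1$ ample divisors, and is therefore connected. Hence our surjection restricts to a nonzero $\varphi$-invariant class in the torsion-free group $H^1(R,\Z_p)$. This is impossible, as the Frobenius eigenvalues on $H^1(R,\Q_p)$ have nonzero weight.
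\end{proof}

\section{Construction of complements}

We now prove Theorem \ref{t-main}. We first attach a cohomology class to a corner, then use it to produce an anticanonical section in a new degree, and finally lower the degree with the Cartier operator.

\subsection{The class of a corner}

Let $k=\overline\F_p$. Let $Z$ be a normal proper $k$-scheme of pure dimension $n$, and let $y\in Z$ be a smooth point with regular parameters $x_1,\dots,x_n$. Let $T\subseteq Z$ be a dense open set which agrees with $\{x_1\cdots x_n\neq0\}$ near $y$. In a small neighbourhood of $y$, put
\[
Z_i=\{x_{i+1}=\dots=x_n=0\},\qquad S_i=Z_i\cap\{x_1\cdots x_i\neq0\}.
\]
Then $S_0=\{y\}$, the set $S_n$ is open in $T$, and $S_{i-1}$ is closed in the locally closed set $S_i\cup S_{i-1}$. We define $e_y$ to be the image of $1$ under the connecting maps
\[
\Z_p=H^0_c(S_0,\Z_p)\to H^1_c(S_1,\Z_p)\to\dots\to H^n_c(S_n,\Z_p)\to H^n_c(T,\Z_p).
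\]

\begin{lemma}\label{l-class}
The class $e_y$ has the following properties.
\begin{enumerate}
\item[(a)] Its image in $H^n_c(T,\Q_p)$ lies in $\Lambda^n(T)$.
\item[(b)] If $\Omega\in H^0(T,\omega_T)$ is a unit multiple of $\dlog x$ at $y$, then $\langle\Omega,e_y\rangle\neq0$.
\item[(c)] If $h\in H^0(T,\cO_T)$ lies in the maximal ideal $\m_y\subset\cO_{Z,y}$, then $\mu_h(e_y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{l-rational}. For the other parts, note that the connecting maps can be formed in cohomology with supports at $y$. Thus $e_y$ modulo $p^a$ comes from a class $\tilde e\in H^n_y(Z,j_!\Z/p^a)$, where $j\colon T\to Z$ is the inclusion.

Put $I_i=x_1\cdots x_i\cO_{Z_i}$ and $J_i=x_1\cdots x_{i-1}\cO_{Z_i}$. Then $I_0=k$, and near $y$ the ideal $I_n$ is the ideal $I$ of $Z\setminus T$. The short exact sequences defining $\tilde e$ map to the sequences of $W_a\cO_Z$-modules
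\[
0\to W_a(I_i)\to W_a(J_i)\to W_a(I_{i-1})\to0.
\]
So the image $\epsilon_a\in H^n_y(Z,W_a(I))$ of $\tilde e$ is the image of $1\in W_a(k)$ under a $W_a(\cO_{Z,y})$-linear map. In particular, $[h]\epsilon_a=0$ for $h\in\m_y$. Near $y$, the map $j_!\Z/p^a\to W_a(I)$ defining $\mu_h$ is the natural map followed by multiplication by $[h]$. This proves (c).

Since $J_i$ is invertible on the smooth $i$-dimensional scheme $Z_i$, we have $H^{i-1}_y(J_i)=0$. For $a=1$ the connecting maps are therefore injective, and $\epsilon_1$ is a nonzero element of the socle of $H^n_y(Z,I)$. The form $\Omega$ identifies $I$ with $\omega_Z$ near $y$. By local duality, the trace $H^n_y(Z,\omega_Z)\to k$ is nonzero on the socle, which proves (b).
\end{proof}

\subsection{A section of degree $-2$ modulo $p-1$}

\begin{proposition}\label{p-key}
Let $k=\overline\F_p$ with $p$ odd, and let $\theta$ and $U$ be as in Subsection \ref{ss-cover}. Suppose that $\theta$ is invertible at a corner adapted to $U$. Then for $c\gg0$ there is a section of $-(c(p-1)-2)K_X$ which is invertible at this corner.
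\end{proposition}

\begin{proof}
Let $(Y,y)$ be the corner, and let $Y'$ be the normalisation of $Y$ in the total ring of fractions of $X'$. Since $\theta$ is invertible at the corner, $Y'\to Y$ is \'etale over $y$. The group $G$ permutes the $p-1$ points over $y$ transitively, and $\Omega$ is a unit multiple of $\dlog x$ at each of them.

As the corner is adapted, there is a dense open set $T$ of both $Y'$ and $U'$ which agrees with $\{x_1\cdots x_n\neq0\}$ near these points. Choose one of them, say $y'$. Let $e$ be the image of $e_{y'}$ in $H=H^n_c(U',\Z_p)$, and write $e=\sum_je_j$ with $e_j\in H_j$.

We claim that $e_1\neq0$. By Lemma \ref{l-class}(b),
\[
\langle\Omega,e_{-1}\rangle=\langle\Omega,e\rangle\neq0.
\]
So $e_{-1}\neq0$, and by Proposition \ref{p-free} it is not torsion. Let $M=\Q[G]e\subseteq H\otimes\Q$. By Lemmas \ref{l-class}(a) and \ref{l-rational}, $M$ lies in $\Lambda^n(U')$, and hence $M\otimes_\Q\Q_p\cong\Q_p[G]e$. This representation contains the character $g\mapsto[g]^{-1}$. A representation of a finite group over $\Q$ is self-dual, so it also contains $g\mapsto[g]$. This proves the claim.

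Write $e_1=p^az$ with $z\in H_1\setminus pH_1$. As $H/p=H^n_c(U',\F_p)$, Lemma \ref{l-witt}(b) gives a form $\eta\in H^0(U',\omega_{U'})$ with
\[
C\eta=\eta\qquad\text{and}\qquad\langle\eta,z\rangle\neq0.
\]
Replacing $\eta$ by one of its eigencomponents, we may assume that $g^*\eta=g^{-1}\eta$. The function $h=\eta/\Omega$ is regular on $U'$ by Lemma \ref{l-eigen}. It is regular at the points over $y$ by Lemma \ref{l-cartier}(c), applied on $Y'$.

Suppose that $h(y')=0$. Being an eigenfunction, $h$ then vanishes at every point over $y$. The translates of $e$ under $G$ are the classes of these points, so $\mu_h$ kills them by Lemma \ref{l-class}(c). Hence $\mu_h$ kills $e_1\in\Z_p[G]e$, and $\mu_h(z)$ is torsion. By Proposition \ref{p-free}, its component in $H_{-1}\otimes W(k)$ is zero. Lemma \ref{l-witt}(c) now gives
\[
0=\langle\Omega,\mu_h(z)\rangle=\langle h\Omega,z\rangle=\langle\eta,z\rangle,
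\]
which is a contradiction.

Thus $h$ is a unit at $y'$. The product $\eta\Omega=h\Omega^2$ is $G$-invariant, so it is a rational section of $\omega_X^{\otimes2}$. It is invertible at the corner, and its poles on $X$ lie in $\Supp\Theta$. For $c\gg0$, the section $\theta^c\eta\Omega$ is as required.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $m$ be the index of $(X,B)$. Write $B=\frac1m\Div(s)$, where $s\in H^0(X,-mK_X)$ is invertible at some corner. It suffices to find
\begin{equation}\label{eq-goal}
\sigma\in H^0(X,-rK_X-\lfloor rB\rfloor)
\end{equation}
which, as a section of $-rK_X$, is invertible at a corner. Indeed, $B^+=\frac1r\Div(\sigma)$ then has all the required properties by Lemma \ref{l-cartier}(d).

Choose $e>0$ with $m\mid p^e-1$, and put
\[
\theta=\Tr_{p^{e-1}}\big(s^{(p^e-1)/m}\big)\in H^0(X,(1-p)K_X).
\]
By Lemma \ref{l-cartier}, $\theta$ is invertible at the corner and $\Tr_p(\theta)$ is a nonzero constant. We rescale $\theta$ so that this constant is $1$. Choose $V$ and $U$ as in Subsection \ref{ss-cover}. By Lemma \ref{l-adapt} we may assume that the corner is adapted to $U$, and we keep it fixed from now on.

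\emph{Case 1: $k=\overline\F_p$.}
Let $\Gamma$ be the monoid of all $N\geq0$ such that some section of $-NK_X$ is invertible at the corner. It contains $p-1$. If $p$ is odd, it also contains $c(p-1)-2$ for some $c$, by Proposition \ref{p-key}. The image of $\Gamma$ in $\Z/m$ is a subgroup. It therefore contains $2$ if $p$ is odd, and $1$ if $p=2$. In both cases there is $N\equiv r\bmod m$ and a section $\tau$ of $-NK_X$ which is invertible at the corner.

Take a power $q>N$ of $p$ with $q\equiv1\bmod m$. Then $q(r+1)-1-N=lm$ for an integer $l$, and $lm\geq qr$. Put
\[
\sigma=\Tr_q(\tau s^l)\in H^0(X,-rK_X).
\]
We have $\Div(\tau s^l)\geq lmB\geq qrB$. By Lemma \ref{l-cartier}, $\Div(\sigma)\geq\lfloor rB\rfloor$ and $\sigma$ is invertible at the corner.

\emph{Case 2: $k$ is arbitrary.}
Let $s_1,\dots,s_d$ be a basis, possibly empty, of the space in \eqref{eq-goal}. Choose $0\neq g\in\cO_{Y,y}$ such that all the $gf_{s_i}$ lie in $\cO_{Y,y}$, and let $L$ be their $k$-span. The required section exists if and only if $g\in L+g\m_y$.

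Suppose that it does not exist. Since $L$ is finite-dimensional, Krull's intersection theorem gives an integer $a$ with
\begin{equation}\label{eq-rank}
g\notin L+g\m_y+\m_y^a.
\end{equation}
This is a condition on the ranks of two subspaces of $\cO_{Y,y}/\m_y^a$.

Spread out all the data over a finitely generated $\F_p$-subalgebra of $k$. After shrinking the base, on every geometric closed fibre the variety is normal, the data $s$, $\theta$, $V$, $U$ and the corner keep the properties listed above, the $s_i$ remain a basis, and \eqref{eq-rank} holds. Such a fibre is defined over $\overline\F_p$, so this contradicts Case 1.
\end{proof}

\section{Applications}

\subsection{Complements and indices of pairs}

\begin{proof}[Proof of Corollary \ref{c-index}]
For (a), put $r_0=r$ if $p$ is odd, and $r_0=\lambda$ if $p=2$. Theorem \ref{t-main} gives an $r_0$-complement $B^+$ with $r_0B^+\geq\lfloor r_0B\rfloor\geq r_0\Delta$. As $r_0$ divides $r$, this proves (a).

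For (b), we may take $\lambda$ to be the least integer such that $\lambda B$ is integral. It then divides the index, so it is prime to $p$, and the previous paragraph gives $B^+\geq B$. The divisor $B^+-B$ is effective and $\Q$-linearly trivial, and hence zero. Thus $r_0(K_X+B)\sim0$.
\end{proof}

\begin{example}[{cf.\ \cite{FMM22}}]\label{e-sharp}
Let $p$ be odd, and let $X$ be the quotient of $(\mathbb P^1)^3$ by the involution which inverts all three coordinates. Let $B$ be the image of the toric boundary. The eight fixed points lie in the torus, so the quotient map is \'etale in codimension one and along the boundary. Hence $(X,B)$ is a log Calabi--Yau pair of coregularity zero with $B$ reduced. The involution multiplies the toric volume form by $-1$, so the index of $(X,B)$ is exactly $2$.
\end{example}

\subsection{Varieties of dense globally $F$-split type}

\begin{proof}[Proof of Corollary \ref{c-ss}]
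After localising $A$, the module $H^0(X_A,-2K_{X_A})$ is free and its formation commutes with base change. By Theorem \ref{t-main}, for a dense set of closed points $t$ there is $D\in|-2K_{X_{\bar t}}|$ such that $(X_{\bar t},\frac12D)$ is log canonical. In particular, $|-2K_X|$ is nonempty.

Suppose that $(X,\frac12D)$ is not log canonical for any $D\in|-2K_X|$. By resolution in characteristic zero and Noetherian induction, we can stratify $|-2K_X|$ so that the universal pair has a simultaneous log resolution over each stratum. On each of these resolutions, some divisor has negative log discrepancy in every fibre. We spread out this finite collection of data. After enlarging $A$, the strata cover the linear system of every geometric closed fibre, and the discrepancies are unchanged. The given set of closed points pulls back to a dense set, so we have reached a contradiction.
\end{proof}

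\end{document}
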